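# A 1.39-Approximation for Weighted Tree Augmentation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time 1.39-approximation algorithm for the Weighted Tree Augmentation Problem with arbitrary nonnegative costs. This improves the ratio $1.5+\varepsilon$ of Traub and Zenklusen and the previous best ratio, 1.49, of Cohen-Addad, Drygala, Klein and Svensson.

## 1. Introduction

In the Weighted Tree Augmentation Problem (WTAP) we are given a tree with edge set $E$, a set $L$ of additional edges called *links*, and costs $c:L\to\mathbb Z_{\ge0}$. We seek a cheapest set of links whose addition makes the tree 2-edge-connected. We identify each link with the edge set of the tree path between its endpoints, so the task is to cover $E$ by links. We assume that the instance is feasible and denote its optimal cost by $\mathrm{OPT}$.

**Previous results.** Frederickson and JáJá [FJ] gave a 2-approximation. Traub and Zenklusen obtained the ratio $1+\ln2+\varepsilon$ [TZ1], and then $1.5+\varepsilon$ by local search [TZ2]. The best previous result is the randomized 1.49-approximation of Cohen-Addad, Drygala, Klein and Svensson [CDKS]. For unit costs, Cecchetto, Traub and Zenklusen [CTZ] obtained 1.393, and a preprint of Kortsarz [K] announces $4/3$.

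**Theorem 1.** *Let $\alpha=446/321<1.3895$. For every fixed $\varepsilon>0$ there is a randomized polynomial-time algorithm for WTAP that always returns a feasible solution and has expected cost at most $(\alpha+\varepsilon)\,\mathrm{OPT}$. In particular, WTAP has a randomized $1.39$-approximation.*

This ratio for arbitrary costs is also below the unit-cost ratio of [CTZ], though not below the one announced in [K].

**Approach and credit.** Following Adjiashvili [A] and Fiorini et al. [FGKS], we divide the links into *inner* and *cross* links and take the better of two solutions. One solution pays twice for inner links and once for cross links. The other is sampled from a linear program, and in its basic form pays once for inner links and twice for cross links. The linear program and its top-down sampling are essentially those of [CDKS]. So is the idea of deleting sampled cross links and repairing the solution with vertical paths. Related savings for unit costs appear in [GKZ, CTZ].

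There are three new ingredients.

1. A selection rule drops every sampled copy of a cross link with probability exactly $1/4$, while controlling the probability that each edge becomes uncovered (Section 4). It uses a random order, as in contention resolution for matchings (see, e.g., [MM]).
2. A charging argument shows that all repairs together cost at most $0.216$ times the LP cost of the inner links (Section 5).
3. A black-box reduction takes general instances to *narrow* ones, on which the linear program is a polynomial-size relaxation (Section 6). It uses the ellipsoid method in the manner of [CTZ].

## 2. Preliminaries

Root the tree arbitrarily. For edges $e,f$, write $e\preceq f$ if $e$ lies on the path from the root to $f$, possibly with $e=f$. An *antichain* is a set of pairwise incomparable edges. *Siblings* are distinct child edges of the same vertex. A path is *vertical* if its edges are pairwise comparable.

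The *apex* of a link is its vertex closest to the root. It divides the link into one or two vertical paths, called *legs*. Legs of different links are regarded as different objects. A leg has the full cost of its link, and buying a leg means buying its link.

We use two known facts.

**Fact A** (standard). The incidence matrix of edges and vertical paths is a network matrix, hence totally unimodular. A cheapest cover of any edge set by given vertical paths can therefore be found in polynomial time, and it costs no more than any fractional cover.

**Fact B** ([FGKS]). WTAP is solvable in polynomial time if every link is vertical or has the root as its apex.

For an edge $e$, let
$$S_e=\{f\succeq e:\ \text{some link contains both } e \text{ and } f\}.$$
An instance is **$k$-narrow** if no set $S_e$ contains an antichain of more than $k$ edges. Sections 3–5 prove the following.

**Theorem 2.** *Fix $k$. For a $k$-narrow instance one can, in polynomial time, deterministically compute a rational number $\Lambda\le\alpha\,\mathrm{OPT}$ and sample a feasible solution of expected cost at most $\Lambda$.*

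## 3. The algorithm for narrow instances

Add every nonempty subpath of every link as a new link of the same cost. This changes neither $\mathrm{OPT}$ nor the sets $S_e$.

**Lemma 3.** *Some optimal solution $O$ covers every edge at most $k$ times.*

*Proof.* Choose an optimal solution of minimum total length. An end edge of one of its links lies in no other of its links, since otherwise that link could be shortened or deleted.

Fix $e$. For each link of $O$ through $e$, take the lowest edge of its leg through $e$. If two different links gave edges $f\preceq f'$, then $f$ would lie in both links. So these edges are distinct and form an antichain in $S_e$. ∎

### Blocks and completions

A child edge of a vertex $v$ is *attached* if some link contains both it and the parent edge of $v$. Otherwise it is *free*. All child edges of the root are free. The *core* $C_v$ consists of the parent edge of $v$ and the attached child edges of $v$. It is empty at the root. By narrowness, $|C_v|\le k+1$.

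Each free child edge of $v$ is the top edge of a *block at $v$*. The block consists of this edge and all edges reached from it by descending through attached edges. The blocks partition $E$, and every leg lies in a single block.

A link is *cross* if it has two legs and both of their top edges are free. All other links are *inner*, and their legs are *inner legs*. The legs of a cross link with apex $v$ start at the top edges of two different blocks at $v$.

For a set $A$ of inner links, let $\operatorname{comp}(A)$ be the minimum cost of a set of cross links and inner legs that covers all edges not covered by $A$.

Such a cheapest *completion* can be found in polynomial time. Indeed, the blocks at a vertex $v$ form a tree rooted at $v$, and these trees partition $E$. Each cross link and each inner leg lies in one of these trees, where it has the root as its apex or is vertical. Give the legs of $A$ cost zero and apply Fact B to each tree.

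### The linear program

A *state* on an edge set $D$ is a set of links, each meeting $D$, that covers every edge of $D$ at least once and at most $k$ times. Its *restriction* to $D'\subseteq D$ consists of those of its links that meet $D'$.

Let $\mathcal D$ consist of all singletons $\{e\}$ and all sets $C_v\cup J$, where $J$ is a set of at most two free child edges of $v$. The variables are a vector $x\in[0,1]^L$ and, for each $D\in\mathcal D$, a probability distribution $\mu_D$ on the states on $D$. The constraints are:

* If $D'\subseteq D$ both belong to $\mathcal D$, then the restriction to $D'$ of a sample from $\mu_D$ has law $\mu_{D'}$.
* If $e\in\ell$, then a sample from $\mu_{\{e\}}$ contains $\ell$ with probability $x_\ell$.

Write $c_{\rm in}(x)=\sum_{\ell\text{ inner}}c(\ell)x_\ell$ and $c_{\rm cr}(x)=\sum_{\ell\text{ cross}}c(\ell)x_\ell$. We minimize
$$1.216\,c_{\rm in}(x)+1.5\,c_{\rm cr}(x).\tag{1}$$
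For fixed $k$ this linear program has polynomial size. The solution $O$ of Lemma 3 gives a feasible point in which every $\mu_D$ is a point mass.

### Sampling

Take an optimal LP solution and process the vertices from the root downwards. At a vertex $v$:

1. Draw a state $\sigma_v$ from $\mu_{C_v}$, conditioned on the state already assigned to the parent edge of $v$, if there is one.
2. Independently for each free child edge $f$, draw a state from $\mu_{C_v\cup\{f\}}$, conditioned on its restriction to $C_v$ being $\sigma_v$.

By restriction, this assigns a state to every child edge of $v$. By induction, each state drawn on a set $D$ has unconditional law $\mu_D$, so all the conditioning is well defined.

Two consecutive edges of a leg lie in a common core. Hence the link of that leg belongs to the states of all edges of the leg, or of none. In the first case we call the leg *present*. Each leg of $\ell$ is present with probability $x_\ell$, and the present legs cover $E$.

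If an inner link has two legs, at most one of their top edges is free. Both top edges then lie in one set on which a state was drawn, so both legs are present or neither is. Let $A$ be the set of inner links whose legs are present. Then $\mathbb E[c(A)]=c_{\rm in}(x)$.

**Proposition 4.** $\ \mathbb E[\operatorname{comp}(A)]\le 0.216\,c_{\rm in}(x)+1.5\,c_{\rm cr}(x)$.

*Proof of Theorem 2, assuming Proposition 4.* Let $\Lambda$ be the smaller of the LP optimum and $\operatorname{comp}(\emptyset)$. If the LP optimum is smaller, return $A$ with a cheapest completion. Otherwise return a cheapest completion of $\emptyset$. In either case the expected cost is at most $\Lambda$.

Let $O_{\rm in}$ and $O_{\rm cr}$ be the costs of the inner and cross links of $O$. The LP optimum is at most $1.216\,O_{\rm in}+1.5\,O_{\rm cr}$. Splitting the inner links of $O$ into legs gives $\operatorname{comp}(\emptyset)\le2O_{\rm in}+O_{\rm cr}$. Hence
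$$\Lambda\le\frac{250}{321}\,(1.216\,O_{\rm in}+1.5\,O_{\rm cr})+\frac{71}{321}\,(2O_{\rm in}+O_{\rm cr})=\frac{446}{321}\,\mathrm{OPT}.\qquad∎$$

The algorithm computes a cheapest completion, so Proposition 4 only requires a good completion to exist. The construction in the next two sections need not be efficient.

## 4. Dropping a quarter of the cross legs

Fix a vertex $v$ and a possible value of $\sigma_v$. In this section and in Lemma 9, all probabilities are conditional on this value.

Let $B_1,\dots,B_n$ be the blocks at $v$, and let $X_i$ be the collection of states of the edges of $B_i$. The variables $X_1,\dots,X_n$ are independent.

A *token of block $i$* is a pair $u=(i,\ell)$, where $\ell$ is a cross link with a present leg in $B_i$. We denote that leg by $P_u$. The *target* of $u$ is the index of the block containing the other leg of $\ell$. The token *covers* all edges of $\ell$, in both blocks.

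For $e\in B_i$, define
$$z(e)=\Pr[\text{some token of block } i\text{ covers } e].$$
Within a block, $z$ is nonincreasing as one moves down.

**Lemma 5.** *For $e\in B_i$, we have $\sum_{h\ne i}\Pr[\text{some token of block } h\text{ covers } e]\ge z(e)$.*

*Proof.* Let $f_i,f_h$ be the top edges of $B_i,B_h$, and consider the links containing both. The set of such links in the state of $f_i$ has the same law as the set of such links in the state of $f_h$. Both laws are the corresponding marginal of $\mu_{C_v\cup\{f_i,f_h\}}$ conditioned on $\sigma_v$. So the $h$-th summand equals the probability that a token of block $i$ with target $h$ covers $e$. Now apply the union bound. ∎

### Locked tokens

We first select tokens that will never be dropped. Give each block $h$ a *time* $t_h$ and a tie-breaker $U_h$. These are uniform on $[0,1)$ and independent of each other and of everything else.

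Let $u=(i,\ell)$ be a token with target $j$. For $h\ne i$, put
$$W_{u,h}=U_h+\max\{|\ell'\cap P_u|:\ (h,\ell')\text{ is a token}\},$$
where $\max\emptyset=0$. For fixed $u$, this variable depends only on $(X_h,U_h)$ and has a continuous distribution function.

Each set $\ell'\cap P_u$ is an initial (top) segment of $P_u$. So for an integer $d\ge1$, we have $W_{u,h}\ge d$ exactly when a token of block $h$ covers the first $d$ edges of $P_u$. If $W_{u,h}\ge1$, a token attaining the maximum, chosen by a fixed rule, is the *offer* of $h$ to $u$. Its target is $i$.

For $t\in[0,1)$, let $\lambda_u(t)$ be the least $\lambda\ge1$ such that
$$1-\prod_{h\notin\{i,j\}}\bigl(1-t\Pr[W_{u,h}\ge\lambda]\bigr)\le\frac t2 .$$
A block $h\notin\{i,j\}$ *alarms* $u$ if $t_h<t_i$ and $W_{u,h}\ge\lambda_u(t_i)$. By independence and continuity,
$$\Pr[u\text{ is alarmed}\mid X_i,\ t_i=t]\le t/2,\quad\text{with equality if }\lambda_u(t)>1.\tag{2}$$
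Whether $u$ is alarmed does not depend on the random data of its target.

The token $u$ is **locked** if $t_i<t_j$ and no block alarms it. If $u$ is locked, set $K_u=-1$. Otherwise let $K_u$ be the length of the initial segment of $P_u$ covered by locked tokens of other blocks.

For $z\in[0,1]$, define
$$F(z)=1-\int_0^1(1-t)\max\{\exp(-tz),\,1-t/2\}\,dt-\frac12\int_0^1\exp(-tz)\,dt-\frac{z^2}{160}.$$

**Lemma 6.** *Fix a possible value of $X_i$ and a token $u$ of block $i$. If $e$ is the $d$-th edge of $P_u$ from the top, then $\Pr[K_u\ge d\mid X_i]\ge F(z(e))$.*

*Proof.* Let $j$ be the target of $u$ and let $z=z(e)$. By Lemma 5 and continuity, there is $\lambda\ge d$ such that the numbers $q_h=\Pr[W_{u,h}\ge\lambda]$, for $h\neq i$, sum to $z$.

Call $h$ a *supplier* if $W_{u,h}\ge\lambda$, and an *early supplier* if also $t_h<t_i$. The offer of a supplier covers $e$. The probability that no supplier has time less than $t$ is
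$$N(t)=\prod_{h\ne i}(1-tq_h)\le\exp(-tz).$$
Consider two events:

* $\mathcal A$: there is an early supplier, and $u$ is not locked.
* $\mathcal B$: there is an early supplier, and the offer of the earliest supplier is not locked.

On $\mathcal A\setminus\mathcal B$ we have $K_u\ge d$. It therefore suffices to show $\Pr[\mathcal A]-\Pr[\mathcal B]\ge F(z)$.

**Step 1: the event $\mathcal A$.** We claim that
$$\Pr[\text{not }\mathcal A\mid t_i=t]\le tN(t)+(1-t)\max\{\exp(-tz),\,1-t/2\}.\tag{3}$$

Suppose first that $\lambda\ge\lambda_u(t)$. An early supplier is then either the target $j$ or a block that alarms $u$. In both cases $u$ is not locked. So the left side of (3) equals $N(t)$, and (3) holds.

Suppose instead that $\lambda<\lambda_u(t)$. Then (2) holds with equality. Every block that alarms $u$ is an early supplier, so an alarm implies $\mathcal A$. Thus $\mathcal A$ can fail in only two ways.

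* We have $t_j<t$ and there is no early supplier. This has probability $t(1-q_j)\prod_{h\notin\{i,j\}}(1-tq_h)\le tN(t)$.
* We have $t_j>t$ and $u$ is not alarmed. This has probability $(1-t)(1-t/2)$.

This proves (3).

**Step 2: the event $\mathcal B$.** For $w\ne i$, put
$$m_w=\max_{h\notin\{i,w\}}q_h,\qquad N_w(s)=\prod_{h\notin\{i,w\}}(1-sq_h),$$
with $m_w=0$ if there is no such $h$.

Condition on a value of $(X_w,U_w)$ for which $w$ is a supplier, on $t_w=s$, and on $t_i>s$. The offer $u'$ of $w$ has target $i$, so it is locked unless it is alarmed. Only blocks $h\notin\{i,w\}$ can alarm it, and their data still have the original independent laws. By (2), $u'$ is alarmed with probability at most $s/2$.

The block $w$ is the earliest supplier with probability $N_w(s)$. Condition on this event as well. It is an intersection of events concerning individual blocks, so the blocks remain independent. For each $h$, the probability that $h$ alarms $u'$ grows by a factor of at most $\gamma=1/(1-sm_w)$.

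It follows that $u'$ is now alarmed with probability at most $\gamma s/2$. To see this, retain each block's alarm independently with probability $1/\gamma$. The retained alarms are independent, and each is no more likely than the corresponding alarm before the last conditioning. So some alarm is retained with probability at most $s/2$. This probability is also at least $1/\gamma$ times the probability that some alarm occurs.

Since $\gamma=1+sm_w\gamma$ and $\gamma N_w(s)\le1$, we have $\gamma N_w(s)\le N_w(s)+sm_w$. Also $\sum_wq_wN_w(s)=-N'(s)$. Summing over $w$ and integrating by parts gives
$$\begin{aligned}\Pr[\mathcal B]&\le\int_0^1(1-s)\,\frac s2\sum_wq_w\bigl(N_w(s)+sm_w\bigr)\,ds\\&=\frac12\int_0^1(1-2s)N(s)\,ds+\frac1{24}\sum_wq_wm_w.\end{aligned}\tag{4}$$

**Step 3: combining the bounds.** In the sum of (4) and the integral of (3), the coefficient of $N(t)$ is $t+(1-2t)/2=1/2$. It remains to prove
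$$\frac12\int_0^1N(t)\,dt+\frac1{24}\sum_wq_wm_w\le\frac12\int_0^1\exp(-tz)\,dt+\frac{z^2}{160}.\tag{5}$$

Let $Q=\sum_hq_h^2$ and $a=t^2Q/2\le1/2$. By Cauchy–Schwarz, $Q^2\le z\sum_hq_h^3\le\sum_hq_h^3$. Hence $a^2\le\frac{t^3}{3}\sum_hq_h^3$. Expanding the logarithm, for $t<1$,
$$\ln N(t)+tz\le-a-\frac{t^3}3\sum_hq_h^3\le-a-a^2\le\ln(1-a).$$
Thus $N(t)\le\exp(-tz)(1-t^2Q/2)$. Since $\int_0^1t^2\exp(-tz)\,dt\ge2-5\exp(-1)>4/25$, we obtain
$$\frac12\int_0^1N(t)\,dt\le\frac12\int_0^1\exp(-tz)\,dt-\frac Q{25}.\tag{6}$$

Let $p\ge p'$ be the two largest of the $q_h$, with $p'=0$ if there is only one. Then $\sum_wq_wm_w=pp'+(z-p)p$. The AM–GM inequality gives
$$pp'\le\tfrac{25}{96}p^2+\tfrac{24}{25}p'^2,\qquad pz\le\tfrac53p^2+\tfrac3{20}z^2.$$
As $\frac{25}{96}+\frac53-1<\frac{24}{25}$, it follows that
$$\sum_wq_wm_w\le\tfrac{24}{25}\,Q+\tfrac3{20}\,z^2.$$
Dividing by 24 and adding (6) proves (5). ∎

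### The dropping rule

The function $F$ is concave, since both integrands in its definition are convex in $z$. We have $F(0)=0$, and direct integration gives
$$F(z)=\begin{cases}1-\dfrac{z-1+\exp(-z)}{z^2}-\dfrac{1-\exp(-z)}{2z}-\dfrac{z^2}{160},&0<z\le\frac12,\\[3mm]\dfrac7{12}-\dfrac{1-\exp(-z)}{2z}-\dfrac{z^2}{160},&\ln2\le z\le1.\end{cases}$$
Let $G$ be the nonincreasing piecewise linear function that interpolates the last row of this table.

| $z$ | $0$ | $1/3$ | $0.5$ | $0.7$ | $0.92$ | $1$ |
|---|---|---|---|---|---|---|
| $F(z)$, rounded down | $0$ | $0.1253$ | $0.1788$ | $0.2206$ | $0.2511$ | $0.2610$ |
| $G(z)$ | $0.25$ | $0.125$ | $0.072$ | $0.03$ | $0$ | $0$ |

At each breakpoint, $G\ge1/4-F$. Since $1/4-F$ is convex,
$$G(z)\ge\max\{0,\,1/4-F(z)\}\qquad(0\le z\le1).\tag{7}$$

**Lemma 7.** *The tokens can be randomly divided into dropped and kept tokens so that the following hold for every $i$ and every possible value of $X_i$.*

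1. *Given $X_i$, each token of block $i$ is kept with probability $3/4$.*
2. *If a token of block $i$ covers $e\in B_i$, then $\Pr[\text{no kept token covers } e\mid X_i]\le G(z(e))$.*

*Proof.* Drop a token $u$ of block $i$ when $K_u$ falls in the top quarter of its distribution given $X_i$. Break ties by an independent coin, so that this event has probability exactly $1/4$. This gives the first claim.

With probability $1/2$ the target of $u$ has an earlier time than $i$, so $\Pr[K_u\ge0\mid X_i]\ge1/2$. Locked tokens are therefore never dropped.

Let $e$ be the $d$-th edge of $P_u$. If no kept token covers $e$, then $u$ is dropped and $K_u<d$. Given $X_i$, this has probability $\max\{0,\,1/4-\Pr[K_u\ge d\mid X_i]\}$. Now apply Lemma 6 and (7). ∎

## 5. The cost of repair

Put $\beta=0.108$ and $\Psi(y)=yG(y)+\int_y^1G(r)\,dr$.

**Lemma 8.** *For all $y\in[0,1]$, we have $\Psi(y)\le\beta(1-y)$.*

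*Proof.* Integration by parts gives $\Psi(y)=\int_y^1r\,|G'(r)|\,dr$. This is zero for $y\ge0.92$.

On a linear piece of $G$ with left endpoint $a$ and slope $-g<0$, the function $\Psi(y)+\beta y$ has derivative $\beta-gy$. On that piece it is therefore at most $\Psi(a)+\beta a+(\beta-ga)^2/(2g)$. The four pieces give the following bounds.

| $a$ | $g$ | $\Psi(a)$ | bound, rounded up |
|---|---|---|---|
| $0$ | $0.375$ | $1109/12000$ | $0.10797$ |
| $1/3$ | $0.318$ | $859/12000$ | $0.10759$ |
| $0.5$ | $0.21$ | $0.0495$ | $0.10353$ |
| $0.7$ | $3/22$ | $0.0243$ | $0.10048$ |

All four are below $\beta$. ∎

Fix a block $B=B_i$. Let $T\subseteq B$ be the set of edges covered by tokens of block $i$. Let $T^*\subseteq B$ be the set covered by kept tokens of any block. Both sets are closed upwards in $B$, and $\Pr[e\in T]=z(e)$. The present inner legs cover $B\setminus T$.

**Lemma 9.** *The set $T\setminus T^*$ can almost surely be covered by inner legs, at an expected cost of at most $\beta$ times the expected cost of the present inner legs in $B$.*

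*Proof.* Let $Z=\{e\in B:z(e)<1\}$. This set is closed downwards in $B$.

For $e\in Z$, let $R(e)$ be the minimum cost of covering $B(e)=\{f\in B:f\succeq e\}$ by inner legs. It is finite, because with positive probability $e\notin T$, and then the present inner legs cover $B(e)$. Define
$$\Delta(e)=R(e)-\sum_{f}R(f),$$
where $f$ runs over the edges of $B$ immediately below $e$.

A vertical path cannot meet both $B(f)$ and $B(f')$ when $f,f'$ are incomparable. This implies $\Delta(e)\ge0$. It also implies that, for every downward closed $Y\subseteq Z$, the minimum cost of covering $Y$ by inner legs is
$$\sum_{f\text{ topmost in }Y}R(f)=\sum_{e\in Y}\Delta(e).\tag{8}$$
Apply (8) to $Y=B\setminus T$, which is almost surely contained in $Z$. Taking expectations gives
$$\sum_{e\in Z}\Delta(e)\,(1-z(e))\le\mathbb E[\text{cost of the present inner legs in }B].\tag{9}$$

Now let $Y=\bigcup_{f\in T\setminus T^*}B(f)$. Since $G(1)=0$, Lemma 7 shows that $Y\subseteq Z$ almost surely.

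Fix $e\in Z$. Let $f_1,\dots,f_m=e$ be the path from the top edge of $B$ to $e$, and write $z_r=z(f_r)$. If $e\in Y$, then this path meets $T$, and its lowest edge in $T$ is not in $T^*$.

The event that this lowest edge is $f_r$ is determined by $X_i$. It has probability $z_r-z_{r+1}$ for $r<m$, and probability $z_m$ for $r=m$. By Lemma 7, the monotonicity of $G$, and Lemma 8,
$$\Pr[e\in Y]\le z_mG(z_m)+\sum_{r<m}(z_r-z_{r+1})\,G(z_r)\le\Psi(z_m)\le\beta\,(1-z(e)).$$
Multiply by $\Delta(e)$, sum over $e\in Z$, and use (8) and (9). Since $T\setminus T^*\subseteq Y$, the lemma follows. ∎

*Proof of Proposition 4.* At every vertex, buy the links of the kept tokens. In every block, also buy the inner legs given by Lemma 9. Together with $A$, these cover every block.

Now average over the core states. Each of the two legs of a cross link $\ell$ yields a kept token with probability $\frac34x_\ell$. So the cross links bought have expected cost at most $1.5\,c_{\rm cr}(x)$.

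Each inner link has at most two legs, and each leg lies in one block. The present inner legs thus have total expected cost at most $2c_{\rm in}(x)$. So the repairs have expected cost at most $2\beta\,c_{\rm in}(x)=0.216\,c_{\rm in}(x)$. ∎

This completes the proof of Theorem 2.

## 6. Reduction to narrow instances

We return to an arbitrary instance. In this section $x\in[0,1]^L$ is a fractional cover, unrelated to the linear program of Section 3.

Write $c(x)=\sum_\ell c(\ell)x_\ell$. A leg $P$ of $\ell$ has *mass* $x_P=x_\ell$. For $e\preceq f$, let $x(e,f)$ be the total mass of the legs containing both $e$ and $f$, and let $x(e)=x(e,e)$. Moving $e$ up or $f$ down cannot increase $x(e,f)$.

To *truncate* a leg is to replace it by a nonempty initial segment. The part removed, which may be empty, is its *tail*. Truncating all legs gives a new instance with the same tree and the same link costs.

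The *penalty* of a leg is the minimum cost of covering its tail by legs of the truncated instance. Let $\operatorname{pen}(\ell)$ be the sum of the penalties of the legs of $\ell$. It is computable by Fact A.

**Lemma 10.** *Let $1/\delta\ge2$ be an integer, and suppose that $1\le x(e)\le1/\delta$ for all $e$. In polynomial time one can truncate the legs so that the resulting instance is feasible and $\delta^{-6}$-narrow, and*
$$\sum_\ell\operatorname{pen}(\ell)\,x_\ell\le16\delta\,c(x).$$

*Proof.* We use two observations.

**(a)** For an antichain of edges $f\succeq e$, we have $\sum_fx(e,f)\le1/\delta$, because a leg contains at most one of these edges.

**(b)** For $\theta>0$, let $\mathcal J(f,\theta)$ be the set of legs that contain $f$ and some $e\preceq f$ with $x(e,f)<\theta$. This set has mass less than $\theta$, because all its members contain $f$ and the lowest such $e$.

*The truncation.* For an edge $g$, let $\tau(g)$ be the highest edge $e\preceq g$ with $x(e,g)\ge\delta$. It exists because $x(g)\ge1$. Among the child edges of each non-leaf vertex, choose one for which $\tau(g)$ has minimum depth, and call it *preferred*.

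A pair $e\prec g$ is *forbidden* if

* **(i)** $g$ is not preferred and $x(e,g)<\delta^3$, or
* **(ii)** $x(e,g)<\delta^5$ and some sibling $g'$ of $g$ has $x(e,g')\ge\delta^3$.

Truncate each leg to its longest initial segment containing no forbidden pair.

Every forbidden pair has $x(e,g)<\delta^3$. Hence a leg with $f$ in its tail belongs to $\mathcal J(f,\delta^3)$. By (b), the truncated legs through any edge have mass at least $1-\delta^3$. So the truncated instance is feasible.

*Narrowness.* Consider $S_e$ in the truncated instance. Suppose that two siblings $g,g'$ lie in $S_e$. Then neither $(e,g)$ nor $(e,g')$ is forbidden. One of the two, say $g'$, is not preferred, so $x(e,g')\ge\delta^3$ by (i). Then $x(e,g)\ge\delta^5$ by (ii). Thus every $g\in S_e$ that has a sibling in $S_e$ satisfies $x(e,g)\ge\delta^5$.

Let $f_1,\dots,f_m$ be an antichain in $S_e$ with $m\ge2$. Let $g_r$ be the highest edge on the path from $e$ to $f_r$ that is above no other member of the antichain. The edges $g_r$ form an antichain, and each has a sibling in $S_e$. By (a), $m\le\delta^{-6}$.

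*Covering a tail.* Say that a leg $P'$ *uses* a leg $P$ if the top edge of $P$ lies on $P'$ and $P$ meets the tail of $P'$. Here both legs are taken before truncation.

Let $f$ lie in the tail of $P'$, and let $e'$ be the top edge of $P'$. Then $x(e',f)<\delta^3$. The legs through $f$ that are outside $\mathcal J(f,\delta^3)$ have mass at least $1-\delta^3\ge1/2$. Each of them still contains $f$ after truncation. None of them contains $e'$, so their top edges lie on $P'$, and $P'$ uses all of them.

The truncations of the legs $P$ used by $P'$, with weights $2x_P$, therefore cover the tail of $P'$ fractionally. By Fact A, the penalty of $P'$ is at most
$$2\sum_{P\text{ used by }P'}c(P)\,x_P.\tag{10}$$

*Each leg is used by little mass.* Fix a leg $P$ with top edge $e$. Suppose that $P'$ uses $P$, and let $g$ be the first edge of the tail of $P'$. Then $e\in P'$. Moreover, either $g\preceq e$, or $g\in P$ and $g\succ e$. We bound the mass of the legs $P'$ in four cases.

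1. Suppose $g\preceq e$. Then $e$ is in the tail of $P'$, so $P'\in\mathcal J(e,\delta^3)$. These legs have mass less than $\delta^3$.

2. Suppose $g\succ e$ and $x(e,g)<\delta$. All these legs contain $e$ and the highest edge $g_0\in P$ with $x(e,g_0)<\delta$. They have mass less than $\delta$.

In the remaining cases, $g\succ e$ and $x(e,g)\ge\delta$. The leg $P'$ contains a forbidden pair $(e',g)$. Since $x(e',g)<\delta^3<x(e,g)$, we have $e'\prec e$. Note that choosing one sibling for each of several distinct edges $g\succ e$ of $P$ gives an antichain below $e$.

3. Suppose the pair is of type (i). We have $\tau(g)\preceq e$, so the preferred sibling $g'$ of $g$ also has $\tau(g')\preceq e$. Hence $x(e,g')\ge\delta$. By (a), there are at most $\delta^{-2}$ possible edges $g$. For each of them, $P'\in\mathcal J(g,\delta^3)$. The total mass is at most $\delta$.

4. Suppose the pair is of type (ii). Some sibling $g'$ of $g$ has $x(e,g')\ge x(e',g')\ge\delta^3$. By (a), there are at most $\delta^{-4}$ possible edges $g$. For each of them, $P'\in\mathcal J(g,\delta^5)$. The total mass is at most $\delta$.

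So $P$ is used by legs of total mass at most $4\delta$. Multiplying (10) by $x_{P'}$ and summing over $P'$ gives
$$\sum_\ell\operatorname{pen}(\ell)\,x_\ell\le8\delta\sum_Pc(P)\,x_P\le16\delta\,c(x).\qquad∎$$

### Proof of Theorem 1

Choose $\delta\le\varepsilon/25$ such that $1/\delta\ge2$ is an integer. Fix an integer budget $b\ge0$. We describe a deterministic polynomial-time procedure that takes a rational vector $x$ and either *accepts* it or returns an inequality that it violates.

First check that $x\in[0,1]^L$, that $c(x)\le b$, and that $x(e)\ge1$ for every edge $e$. If a check fails, return the violated inequality.

Otherwise let $H=\{e:x(e)>1/\delta\}$. The legs $P$, with weights $\delta x_P$, cover $H$ fractionally. By Fact A we can cover $H$ at cost at most $2\delta\,c(x)$.

Contract the edges of $H$. Each link becomes a path in the contracted tree. Discard the links that become empty and give them penalty zero. Apply Lemma 10 to the contracted instance to obtain a $\delta^{-6}$-narrow instance $I'$. Then compute the number $\Lambda\le\alpha\,\mathrm{OPT}(I')$ of Theorem 2. If no edges remain, take $\Lambda=0$.

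Any solution of the original instance gives a solution of $I'$: take its truncated links and add a cheapest cover of each tail. So the incidence vector $y$ of every original solution satisfies
$$\alpha\sum_\ell\bigl(c(\ell)+\operatorname{pen}(\ell)\bigr)\,y_\ell\ge\Lambda.\tag{11}$$
If $x$ violates (11), return this inequality. Otherwise accept $x$.

Suppose $x$ is accepted. Sample a solution of $I'$ by Theorem 2, replace its links by the original links, and add the cover of $H$. The result is feasible. By (11) and Lemma 10, its expected cost is at most
$$\Lambda+2\delta\,c(x)\le\bigl(\alpha(1+16\delta)+2\delta\bigr)\,b\le(\alpha+\varepsilon)\,b.\tag{12}$$

It remains to find an accepted vector for some budget $b\le\mathrm{OPT}$. Let $\mathcal Q_b$ be the polytope defined by the initial checks and by all inequalities (11) that can arise. Each inequality (11) is determined by $H$ and the truncation, and does not otherwise depend on $x$. So there are finitely many of them, and each has encoding length polynomial in the input size. If $b\ge\mathrm{OPT}$, then $\mathcal Q_b$ contains the incidence vector of an optimal solution.

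Run the ellipsoid method for the nonemptiness of $\mathcal Q_b$ [GLS, Theorem 6.4.1], using our procedure as the oracle, and stop as soon as a vector is accepted. Until then the procedure acts as a correct separation oracle. So in polynomial time we either obtain an accepted vector or conclude that $\mathcal Q_b=\emptyset$. The latter implies $b<\mathrm{OPT}$.

The run with $b=c(L)$ must accept. Binary search therefore finds a budget $b$ whose run accepts and for which either $b=0$ or the run with budget $b-1$ reports emptiness. In both cases $b\le\mathrm{OPT}$, and (12) proves the theorem. ∎
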